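\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Comm}{Comm}

\begin{document}
\title{Kropholler's conjecture and the relative torus theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kropholler's conjecture on splittings of groups, relative to an arbitrary family of subgroups. We use it to extend the relative algebraic torus theorem beyond virtually polycyclic subgroups. The subgroup need only be virtually polycyclic modulo a normal subgroup to which the almost invariant set is adapted, and no minimality is assumed.
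\end{abstract}

\tableofcontents

\section{Introduction}

Stallings \cite{Sta} showed that a finitely generated group $G$ with a nontrivial almost invariant subset splits over a finite subgroup. A set which is almost invariant over an infinite subgroup $H$ need not yield a splitting, as triangle groups show. The algebraic torus theorem of Dunwoody and Swenson \cite{DS} describes the exceptions when $H$ is virtually polycyclic ($VPC$). Scott and Swarup obtained a relative version in Theorem 15.2 of \cite{SS}. There $G$ is countable and finitely generated relative to a finite family $\cS$ of subgroups. It has a nontrivial $\cS$--adapted almost invariant subset over a $VPC$ group of Hirsch length $n+1$, and none over a $VPC$ group of smaller length. They conclude that $G$ has an adapted splitting over a $VPC$ group of length $n+1$, or is $VPC$, or is $VPC$--by--Fuchsian.

Both proofs treat weak and strong crossing separately, and both control weak crossing by minimising Hirsch length. For general $H$ no such minimum is available, and the weak crossing case is a conjecture made by Kropholler in 1988. It asserts that if a finitely generated group $G$ has a nontrivial $H$--almost invariant subset $X$ with $XH=X$, then $G$ splits over a subgroup commensurable with a subgroup of $H$. It was proved for Poincar\'e duality groups by Kropholler and Roller \cite{KR}, for $VPC$ and for finitely generated commensurated subgroups by Dunwoody and Roller \cite{DR}, for quasiconvex subgroups of hyperbolic groups by Sageev \cite{Sag97}, and under an $\ell^2$ hypothesis by Kar and Niblo \cite{KN}. The most general results we know of are those of Hagen and Touikan \cite{HT}, who assume that the dual cube complex is cocompact, and of Petrosyan \cite{Pet}, who assumes finite splitting height. Dunwoody \cite{Dun} describes the gaps in two attempts at the general case.

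In this paper we prove the conjecture, relative to a family $\cS$ which may be infinite (Theorem \ref{krop}). We then prove a torus theorem which contains both it and the theorem of Scott and Swarup (Theorem \ref{torus}). The only hypothesis on $H$ is that $X$ is adapted to some normal subgroup $N$ of $H$ with $H/N$ virtually polycyclic. Kropholler's conjecture is the case $N=H$, and the torus theorems above are the case $N=1$. The hypothesis is automatic if $N$ has property (T), or more generally property FW \cite{Cor}. We also deduce the torus theorem for slender groups which have no infinite descending chain of subgroups of infinite index. We have not been able to remove this chain condition.

In section \ref{prelim} we reformulate almost invariant sets as cuts of an infinite cube. In section \ref{lines} we choose the subgroup over which to work. The tool for this is a direct sum decomposition, which replaces the descending chain conditions of earlier proofs. In section \ref{area} we minimise area, using Bergman's lexicographic norm \cite{Ber}, Kropholler's corner lemma \cite{Kro}, and an exchange argument modelled on those for least area surfaces \cite{FHS}. In section \ref{kropsec} we show that the resulting cube complex is cocompact, so that the panel collapse of \cite{HT} applies. Sections \ref{crossing} and \ref{circle} treat strong crossing. Their plan is that of \cite{DS}, \cite{Bow} and sections 11 and 12 of \cite{SS}, but we give complete arguments, as our subgroups need not be finitely generated. Section \ref{torussec} contains the torus theorem.

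\section{Preliminaries}\label{prelim}

For subgroups $K$ and $K'$ of $G$, we write $K\preceq K'$ if $K\cap K'$ has finite index in $K$. We write $K\sim K'$ if they are commensurable, and $K\prec K'$ if $K\preceq K'$ and $K\not\sim K'$. They are \emph{comparable} if $K\preceq K'$ or $K'\preceq K$. We use the same symbols for commensurability classes $[K]$, on which $G$ acts by conjugation.

A subset of $G$ is \emph{$K$--finite} if it lies in finitely many cosets $Kg$. A subgroup $M$ is $K$--finite if and only if $M\preceq K$, and a set which is both $K$--finite and $K'$--finite is $(K\cap K')$--finite. We denote complement by $*$ and symmetric difference by $+$ or $\triangle$. Two sets are \emph{$K$--almost equal} if their symmetric difference is $K$--finite.

A subset $X$ of $G$ is \emph{$H$--almost invariant} if $HX=X$ and $X+Xg$ is $H$--finite for all $g$. It is \emph{trivial} if $X$ or $X^*$ is $H$--finite. It is \emph{adapted} to a subgroup $S$ if it is $H$--almost equal to an $H$--almost invariant set $X'$ with $X'S=X'$. (Definition 5.2 of \cite{SS} allows $X'$ to be invariant under a commensurable subgroup, but one can then replace $X'$ by $HX'$.) A splitting is adapted to $S$ if $S$ fixes a vertex of its tree. Adapted to a family means adapted to each member.

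\begin{definition}
A group $G$ with a family $\cS$ of subgroups is \emph{relatively finitely generated} if $G$ is countable and is generated by a finite set together with finitely many members of $\cS$.
\end{definition}

From now on $(G,\cS)$ is relatively finitely generated, and $X$ is a nontrivial $\cS$--adapted $H$--almost invariant subset of $G$. Let $W=G/H$, and let $Q$ be the set of subsets of $W$ which differ from $\{gH:1\in gX\}$ by a finite set. Then $Q$ is countable, and $G$ acts on it preserving the metric $d(x,y)=|x\triangle y|$. The next lemma is standard; see \cite{Cor}.

\begin{lemma}\label{ell}
For a subgroup $S$ the following are equivalent: $X$ is adapted to $S$; $S$ fixes a point of $Q$; $S$ has bounded orbits in $Q$. The group $G$ itself has unbounded orbits.
\end{lemma}

\begin{proof}
The map $x\mapsto\{g:H\in gx\}$ identifies $Q$ with the $H$--almost invariant sets which are $H$--almost equal to $X$, and points fixed by $S$ with sets $X'$ such that $X'S=X'$. A bounded orbit has a circumcentre $\phi$ in the affine Hilbert space $1_x+\ell^2(W)$, and then $\{w:\phi(w)>1/2\}$ is a fixed point in $Q$. A point fixed by $G$ would be $\emptyset$ or $W$, making $X$ trivial.
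\end{proof}

We call such subgroups, and their elements, \emph{elliptic}. For $A\subset Q$ and $x,y\in Q$ put
\[
A(x)=\{g:gx\in A\},\qquad \delta_{xy}A=A(x)+A(y).
\]

\begin{definition}
A \emph{$K$--cut}, or cut over $K$, is a $K$--invariant subset $A$ of $Q$ such that every $\delta_{xy}A$ is $K$--finite. Its \emph{sides} are $A$ and $A^*$. A subgroup $M$ \emph{crosses} $A$ if neither $M\cap A(x)$ nor $M-A(x)$ is $K$--finite. The cut is \emph{nontrivial} if $G$ crosses it. Two cuts over commensurable groups are \emph{equivalent} if the sets $A(x)$ are $K$--almost equal.
\end{definition}

These notions do not depend on $x$. The set $A(x)$ is $K$--almost invariant and is adapted to every elliptic subgroup. Only finitely many translates $gA$, indexed by $G/K$, separate two given points. For $w\in W$, the set $\{x:w\in x\}$ is a nontrivial cut over the stabiliser of $w$.

We say that $k$ \emph{skewers} $A$ if $k^nx\in A$ and $k^{-n}x\notin A$ for all large $n$. Then the cosets $Kk^n$ are distinct. So the condition does not depend on $x$, and every subgroup containing $k$ crosses $A$.

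\begin{lemma}\label{corner}
Let $A$ be a $K$--cut and $A'$ a $K'$--cut.
\begin{enumerate}
\item If $A$ separates $x$ and $y$, then $G_x\cap G_y\preceq K$.
\item If $K\cap A'(x)$ is $K'$--finite and $K'\cap A(y)$ is $K$--finite, for some $x$ and $y$, then $A\cap A'$ is a $(K\cap K')$--cut.
\end{enumerate}
\end{lemma}

\begin{remark}
Part 2) is Kropholler's corner lemma \cite{Kro}, in the form of Lemma 11.5 of \cite{SS}.
\end{remark}

\begin{proof}
1) The group $G_x\cap G_y$ lies in $\delta_{xy}A$.

2) The hypothesis holds for all $x$ and $y$. Write $\delta_{xy}A$ as a finite union of cosets $Kg_i$. If $kg_i$ lies in $\delta_{xy}(A\cap A')$, then $k$ lies in $A'(g_ix)$ or $A'(g_iy)$, and so in a $(K\cap K')$--finite set. The same applies to $\delta_{xy}A'$, and $\delta_{xy}(A\cap A')\subset\delta_{xy}A\cup\delta_{xy}A'$.
\end{proof}

\section{Boxes and lines}\label{lines}

In this section and the next two, we assume that $H$ is elliptic. Fix $c\in Q$ fixed by $H$, and put $c_w=gc$ for $w=gH$. For a subgroup $K$, let $Q_K$ be the set of points of $Q$ with finite $K$--orbit. Our aim is the following.

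\begin{proposition}\label{choice}
One of the following holds.
\begin{enumerate}
\item There are $K\le H$ and a $K$--cut $A_0$ such that every $K$--cut which agrees with $A_0$ on $Q_K$ is nontrivial.
\item $G$ acts on a tree, with a hyperbolic element, so that elliptic subgroups fix vertices and each edge group is $\preceq$ a conjugate of $H$.
\end{enumerate}
\end{proposition}

Suppose that $G$ is generated by a finite set $\Omega$ and $S_1,\dots,S_m\in\cS$, and choose $c_i\in Q$ fixed by $S_i$. The translates of the pairs $\{c,c_i\}$ and $\{c,sc\}$, $s\in\Omega$, are the edges of a connected graph $\Gamma$. Let $V\subset Q$ be its vertex set.

\begin{lemma}\label{double}
Let $A$ be a $K$--cut with $K\le H$. Given $g$, let $D$ be the side of $A$ not containing $gc$, and $D'$ the side of $gA$ not containing $c$. Then $D\cap D'\cap V$ is empty for all $g$ outside finitely many double cosets $KgK$.
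\end{lemma}

\begin{proof}
If the set is not empty, some edge of $\Gamma$ has just one end $x$ in $D\cap D'$. Replacing $g$ by $g^{-1}$ and translating if necessary, we may assume that $A$ separates the ends of this edge. There are finitely many such edges modulo $K$. For each, $gA$ separates $x$ from $c$ for only finitely many cosets $gK$.
\end{proof}

\begin{lemma}\label{hyp}
Some element of $G$ has unbounded orbits in $Q$.
\end{lemma}

\begin{proof}
Let $A=\{x:H\in x\}$. As $c$ is infinite with infinite complement, any two points of $Gc$ lie in a common translate of $A$, and in a common translate of $A^*$. So $A\cap Gc$ and $A^*\cap Gc$ are unbounded.

Now restrict all sets to $V$. Only finitely many translates of $A$ can equal $A$ or $A^*$. So by Lemma \ref{double}, if $g_1c\in A$ is far from $c$, a side of $g_1A$ is properly contained in $A$. Similarly a side of some $g_2A$ is properly contained in $A^*$. Hence one of $g_1$, $g_2$, $g_1g_2$ maps $A$ or $A^*$ properly into itself. If, say, $gA\subsetneq A$ and $x\in A-gA$, then $gA,\dots,g^nA$ all separate $x$ from $g^nx$.
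\end{proof}

\subsection{The decomposition}

Let $\m$ be the $\Z_2$--vector space of finite subsets of $Q$ of even size. It is spanned by the elements $\partial(x,y)=\{x\}+\{y\}$. For $A\subset Q$ and $z\in\m$, let $\langle A,z\rangle$ be $|A\cap z|$ modulo $2$.

For a finite set $\lambda\subset W$ and $w\in\lambda$, we define the \emph{box}
\[
\Delta(w,\lambda)=\{c_w\triangle\mu:\mu\subset\lambda\}\in\m .
\]
The pointwise stabiliser $G_\lambda$ of $\lambda$ fixes every point of the box. We call $[G_\lambda]$ the \emph{type} of the box. Let $\m_\sigma$ be the span of the boxes of type $\sigma$, so that $g\m_\sigma=\m_{g\sigma}$.

\begin{lemma}\label{decomp}
We have $\m=\bigoplus_\sigma\m_\sigma$. Let $p_\sigma$ denote the projections. If $[K]$ is a type, $z\subset Q_K$ and $p_\tau z\ne0$, then $[K]\preceq\tau$.
\end{lemma}

\begin{proof}
If $\nu=(x\triangle c_w)-\{w\}$, then $\partial(x,x\triangle\{w\})$ is the sum of the boxes $\Delta(w,\mu\cup\{w\})$ over all $\mu\subset\nu$. So boxes span $\m$.

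Let $K=G_\lambda$ and $w\in\lambda$, and let $W_K$ be the union of the finite $K$--orbits in $W$. A point $x$ lies in $Q_K$ if and only if $x\triangle c_w\subset W_K$. So
\[
\pi(x)=(x\cap W_K)\cup(c_w-W_K)
\]
defines a retraction of $Q$ onto $Q_K$, which we extend linearly to $\m$. If $K\preceq G_{\lambda'}$, then $\Delta(w',\lambda')$ lies in $Q_K$ and is fixed by $\pi$. Otherwise some $u\in\lambda'$ lies outside $W_K$. Then $\pi$ identifies each $x$ with $x\triangle\{u\}$, and so kills the box. Thus $\pi$ is the identity on $\m_\tau$ if $[K]\preceq\tau$, and is zero on $\m_\tau$ otherwise.

Given a relation $\sum z_\tau=0$, apply $\pi$ with $[K]$ maximal among the types of the nonzero terms. This gives $z_{[K]}=0$, so the sum is direct. The last assertion follows from $\pi z=z$.
\end{proof}

A subset $\phi$ of $Q$ is a \emph{cylinder} if there is a finite set $F\subset W$ such that membership of $x$ in $\phi$ depends only on $x\cap F$.

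\begin{lemma}\label{pure}
Let $\phi$ be a cylinder, let $\sigma=[G_\lambda]$, and let $w\in\lambda$. Then
\[
A=\{x:\langle\phi,p_\sigma\partial(x,c_w)\rangle=1\}
\]
is a $K$--cut for some subgroup $K$ of finite index in $G_\lambda$.
\end{lemma}

\begin{proof}
As $\pi p_\sigma=p_\sigma$, we may replace $\phi$ by $\pi^{-1}\phi$, and so assume that each element of $F$ has finite $G_\lambda$--orbit. Let $K$ be the subgroup of $G_\lambda$ fixing $F$ pointwise. It preserves $\phi$, $\sigma$ and $c_w$, and hence $A$.

Write $\partial(x,y)$ as a finite sum of boxes $\Delta(w_j,\lambda_j)$. If $g\in\delta_{xy}A$, then for some $j$ the box $\Delta(gw_j,g\lambda_j)$ has type $\sigma$ and pairs nontrivially with $\phi$. This forces $g\lambda_j\subset F$. There are finitely many maps $\lambda_j\to F$, and the elements $g$ inducing one of them form a coset $G_{g\lambda_j}g$. As $G_{g\lambda_j}\sim K$, the set $\delta_{xy}A$ is $K$--finite.
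\end{proof}

\subsection{Lines}

Consider a sequence $x_n=g_nx$, $n\in\Z$, such that $g_n^{-1}g_{n+1}$ takes finitely many values and $d(x,x_n)\to\infty$ as $|n|\to\infty$. Let $B$ be a cut over an elliptic subgroup. Then $d(x,gx)$ is bounded on each $\delta_{yy'}B$, so $B$ separates $g_ny$ from $g_ny'$ for only finitely many $n$. Hence as $n\to+\infty$ the points $g_ny$ eventually stay in one side of $B$, independent of $y$. The same holds as $n\to-\infty$. If these two sides differ, we say that $B$ \emph{separates the ends}. Such a cut is nontrivial, since a trivial one has a side meeting $Gx$ in a bounded set.

In particular $g_ny$ converges pointwise, as $n\to\pm\infty$, to subsets $\xi^\pm$ of $W$. We call the sequence a \emph{line} if $\xi^+$ and $\xi^-$ are distinct and do not lie in $Q$.

If $g$ has unbounded orbits, then $(g^nx)$ is a line. For $x\triangle gx$ meets only finitely many $\langle g\rangle$--orbits in $W$. So there is an infinite orbit on which $x$ differs finitely from a half-line. On this orbit one of $\xi^\pm$ is empty and the other is full.

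For a line, and a cut $B$ over an elliptic subgroup, put
\[
I_\sigma(B)=\sum_n\langle B,p_\sigma\partial(x_n,x_{n+1})\rangle .
\]
Each $\partial(x_n,x_{n+1})$ is the translate by $g_n$ of a sum of boxes from a fixed finite list. So only finitely many pairs $(n,\sigma)$ contribute, and $\sum_\sigma I_\sigma(B)=1$ exactly when $B$ separates the ends. Let $\Sigma$ be the set of types $\sigma$ such that $I_\sigma(B)\neq0$ for some such $B$. It is not empty, as $\xi^+\ne\xi^-$.

\begin{lemma}\label{sep}
If $\sigma\in\Sigma$, there is a $K$--cut $A_0$ which separates the ends, where $[K]=\sigma$ and $K$ lies in a conjugate of $H$. If $\sigma$ is minimal in $\Sigma$, then every $K$--cut which agrees with $A_0$ on $Q_K$ separates the ends.
\end{lemma}

\begin{proof}
Let $I_\sigma(B)=1$, and let $Y$ be the union of the translates by all the $g_n$ of the boxes in our list. In the compact space $2^W$, the only limit points of $Y$ are $\xi^\pm$. These are distinct and not in $Y$, and $B$ is constant on $Y$ near each of them. So $B$ agrees on $Y$ with a clopen set, that is, with a cylinder $\phi$. Let $A_0$ be given by Lemma \ref{pure}. Then
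\[
\sum_n\langle A_0,\partial(x_n,x_{n+1})\rangle=\sum_n\langle\phi,p_\sigma\partial(x_n,x_{n+1})\rangle=I_\sigma(B)=1 .
\]

Now let $\sigma$ be minimal, let $A$ be a $K$--cut agreeing with $A_0$ on $Q_K$, and put $U=A+A_0$. If $I_\tau(U)\ne0$, then $\tau\in\Sigma$, and $U$ is not constant on some box of type $\tau$. Lemma \ref{corner} gives $\tau\preceq\sigma$, so $\tau=\sigma$. But boxes of type $\sigma$ lie in $Q_K$, which misses $U$. Hence every $I_\tau(U)$ vanishes, and $A$ separates the ends.
\end{proof}

\begin{proof}[Proof of Proposition \ref{choice}]
If $\Sigma$ has a minimal element for some line, then 1) follows from Lemma \ref{sep} after conjugating. So suppose that for every line, $\Sigma$ contains an infinite strictly descending chain.

Let $g$ be given by Lemma \ref{hyp}. For the line $(g^nc)$, the set $\Sigma$ lies in finitely many $\langle g\rangle$--orbits. So after replacing $g$ by a nonzero power, there is $\sigma\in\Sigma$ with $g\sigma\prec\sigma$. Take $K$ and $A_0$ from Lemma \ref{sep}, and a point $y$ fixed by $K$. As $K\preceq g^{-1}Kg$, we have $g^{-1}y\in Q_K$.

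Let $\xi=\lim_{n\to\infty}g^{-n}y$. We claim that $G$ fixes $\xi$. If $a\xi\ne\xi$, the points $g^ny$ for $n\le0$ and $ag^{-n}y$ for $n\ge1$ form a line. With finitely many exceptions, the types in its set $\Sigma$ have the form $g^{-n}\tau$ or $ag^{-n}\tau$, where $n\ge0$ and $\tau$ is one of the finitely many types with $p_\tau\partial(y,g^{-1}y)\ne0$. A descending chain therefore yields such a $\tau$, and $m>0$, with $g^{-m}\tau\prec\tau$. Lemma \ref{decomp} gives $\sigma\preceq\tau$.

Choose $L$ in the class $\tau$ and a point $y'$ fixed by $L$. As $\tau\preceq g^{2mk}\tau$, we have $g^{2mk}y'\in Q_L$ for all $k\ge0$. For large $k$, the cut $A_0$ separates $g^{-mk}y'$ from $g^{mk}y'$, so $g^{mk}A_0$ separates $y'$ from $g^{2mk}y'$. Lemma \ref{corner} now gives
\[
\tau\preceq g^{mk}\sigma\prec\sigma\preceq\tau .
\]
This contradiction proves the claim.

Thus $\xi$ is $\emptyset$ or $W$. Replacing $X$ by $X^*$ if necessary, we assume that $\xi=\emptyset$. The formula $\chi(a)=|ax-x|-|x-ax|$ does not depend on $x\in Q$. It defines a homomorphism $G\to\Z$ which vanishes on elliptic subgroups. Give $aH\in W$ the height $\chi(a)$.

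Let $x\in Q$. As $g^{-n}x\to\emptyset$, the set $x$ lies in the union of the backward $g$--orbits of the finite set $x-g^{-1}x$. So it meets finitely many $\langle g\rangle$--orbits, each in a set which differs finitely from $\emptyset$ or from a backward half-line. The number of half-lines is $\chi(g)$, and this is positive because $x$ is infinite. Hence $x$ has finitely many elements of each height, and these heights are not bounded below.

Let $x_{\le n}$ be the part of $x$ of height at most $n$. Form a graph with vertices the pairs $(n,x_{\le n})$, for $n\in\Z$ and $x\in Q$, joining $(n,x_{\le n})$ to $(n-1,x_{\le n-1})$. It is connected, as any two points of $Q$ differ finitely. Each vertex has just one lower neighbour, so it is a tree. The group $G$ acts on it, $g$ is hyperbolic, and a subgroup fixing $x$ fixes $(0,x_{\le0})$. The stabiliser of $(n,x_{\le n})$ preserves heights and the nonempty set $x_{\le n}$, so it has a finite orbit in $W$. This proves 2).
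\end{proof}

\section{Cuts of least area}\label{area}

Enumerate the pairs of points of $Q$ as $(x_i,y_i)$, $i\ge1$. For a $K$--invariant function $\psi:Q\to\Z$, put
\[
\|\psi\|_i=\sum_{g\in K\backslash G}|\psi(gx_i)-\psi(gy_i)| .
\]
We identify a set with its indicator function, so a $K$--invariant set is a $K$--cut exactly when all these numbers are finite. We call the sequence $(\|A\|_i)$ the \emph{area} of $A$, and order areas lexicographically. The area of $gA$, as a $gKg^{-1}$--cut, equals that of $A$.

\begin{proposition}\label{least}
Let $K\le H$ and let $A_0$ be a $K$--cut. Among the $K$--cuts which agree with $A_0$ on $Q_K$ there is one, $A$, of least area. If $K$ and $gKg^{-1}$ are not comparable, then some side of $A$ is disjoint from some side of $gA$.
\end{proposition}

\begin{proof}
Let $\mathcal M_0$ be the set of $K$--cuts agreeing with $A_0$ on $Q_K$. Let $\mathcal M_i$ consist of those members of $\mathcal M_{i-1}$ at which $\|\cdot\|_i$ takes its least value $m_i$. Choose $A_i\in\mathcal M_i$, and let $A$ be the pointwise limit of a subsequence. Then $A$ is $K$--invariant, agrees with $A_0$ on $Q_K$, and has $\|A\|_i\le m_i$ for every $i$. So $A\in\mathcal M_0$, and by induction $A$ lies in every $\mathcal M_i$.

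Suppose that $K$ and $K'=gKg^{-1}$ are not comparable, and put $L=K\cap K'$. By part 1) of Lemma \ref{corner}, $A$ has a side $D$ disjoint from $Q_{K'}$, and $gA$ has a side $D'$ disjoint from $Q_K$. As $K$ fixes $c\notin D'$ and $K'$ fixes $gc\notin D$, part 2) shows that $B=D\cap D'$ is an $L$--cut. We suppose that $B$ and $D^*\cap D'^*$ are both nonempty, and obtain a contradiction.

Among the cosets $Lh$ in $\delta_{x_iy_i}B$, let $a_i$ be the number which lie in $\delta_{x_iy_i}D$, and $b_i$ the number which do not. Define $a'_i$ and $b'_i$ in the same way using $D'$. A pair separated by $B$ is separated by $D$ or by $D'$, so $b_i\le a'_i$ and $b'_i\le a_i$. These inequalities are strict when $x_i\in B$ and $y_i\in D^*\cap D'^*$. So one of the sequences $b-a$ and $b'-a'$ is lexicographically negative. By symmetry we may assume that $b_i=a_i$ for $i<n$, and $b_n<a_n$.

Let $f=\sum_{k\in K/L}1_{kB}$. This function is $K$--invariant, is supported in $D$, and vanishes on $Q_K$. It is finite, because a translate $kB$ containing $x$ separates $x$ from $c$. Put
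\[
D_j=\{x\in D:f(x)<j\},\qquad \psi=\sum_{j=1}^N1_{D_j}=N1_D-\min(f,N).
\]
The sets $D_j$ are nested, so $\|\psi\|_i=\sum_{j=1}^N\|D_j\|_i$.

For $h\in G$, let $e(h)$ be the number of cosets $kL$ such that $kB$ separates $hx_i$ from $hy_i$. This is the number of cosets of $L$ in $Kh\cap\delta_{x_iy_i}B$. If $D$ does not separate the two points, then $|\psi(hx_i)-\psi(hy_i)|\le e(h)$. If $D$ does separate them, then $f$ vanishes at one and equals $e(h)\le a_i$ at the other. In this case the difference equals $N-e(h)$, provided that $N\ge a_i$. Summing over $K\backslash G$, we obtain
\[
\sum_{j=1}^N\|D_j\|_i\le N\|D\|_i+b_i-a_i\qquad\text{whenever }N\ge a_i .
\]
In particular each $D_j$ is a $K$--cut. It agrees with $D$ on $Q_K$, so its area is at least that of $D$. Take $N\ge a_1,\dots,a_n$. The inequality shows successively, for $i<n$, that $\|D_j\|_i=\|D\|_i$ for all $j\le N$. For $i=n$ it then gives a contradiction.
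\end{proof}

\section{Kropholler's conjecture}\label{kropsec}

We will use the following consequence of the work of Hagen and Touikan.

\begin{theorem}[\cite{HT}]\label{collapse}
Let $G$ act cocompactly on a CAT(0) cube complex $\Psi$, and suppose that each hyperplane stabiliser fixes a point. Then $\Psi$ retracts equivariantly onto a $G$--tree, each of whose edge groups is $\preceq$ a hyperplane stabiliser of $\Psi$.
\end{theorem}

To obtain this form, first subdivide to remove inversions. Each hyperplane is bounded, as its stabiliser is cocompact on it and fixes a point. Suppose some hyperplane is not a point. Then panel collapse, the first theorem of \cite{HT}, retracts $\Psi$ equivariantly onto a CAT(0) cube complex $\Psi_\bullet$ of lower complexity, on which $G$ acts cocompactly without inversions. Each hyperplane of $\Psi_\bullet$ lies in a hyperplane of $\Psi$, and in only finitely many. So the hypothesis is inherited, and repetition ends with a tree.

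\begin{theorem}[Kropholler's Conjecture]\label{krop}
Let $(G,\cS)$ be relatively finitely generated, and let $X$ be a nontrivial $H$--almost invariant subset of $G$ which is adapted to $\cS$ and to $H$. Then $G$ has a splitting, adapted to $\cS$ and to $H$, over a subgroup commensurable with a subgroup of $H$.
\end{theorem}

\begin{remark}
Kropholler's formulation, for finitely generated $G$, assumes $XH=X$ but not $HX=X$. Dunwoody and Roller \cite{DR} showed that one can then find a nontrivial $L$--almost invariant set $Y$ with $L\le H$ and $LYH=Y$; see also \cite{Pet}. So that formulation follows too.
\end{remark}

\begin{proof}
It suffices to establish alternative 2) of Proposition \ref{choice}. For we can then collapse all orbits of edges except one which meets the axis of a hyperbolic element.

So suppose that alternative 1) holds. The $K$--cut $A$ of Proposition \ref{least} is then nontrivial. Its translates define walls in $V$. Let $\Psi$ be the dual cube complex \cite{Sag95}. Each wall arises from finitely many cosets $gK$, so its stabiliser is commensurable with a conjugate of $K$. Call two walls transverse if each side of one meets each side of the other. By Lemma \ref{double}, the walls transverse to a given wall form finitely many orbits under its stabiliser. By Proposition \ref{least}, transverse walls have comparable stabilisers.

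Any finite family of pairwise transverse walls therefore has a member $\alpha$ whose stabiliser $G_\alpha$ is $\preceq$ all the others. The other members have finite $G_\alpha$--orbits and are transverse to $\alpha$, so they lie in a finite set determined by $\alpha$. Hence such families have bounded size and form finitely many $G$--orbits. Maximal cubes of $\Psi$ correspond to maximal such families, so $\Psi$ is finite dimensional and $G$ acts cocompactly, as in \cite{Sag97}.

Suppose that $S$ fixes $q\in Q$. For $s\in S$, the number of translates of $A$ separating $c$ from $sc$ is at most twice the number separating $c$ from $q$. So $S$ has bounded orbits in $\Psi$ and fixes a point. This applies in particular to hyperplane stabilisers. On the other hand $G$ has unbounded orbits, by Lemma \ref{ell} applied to $A(c)$. Theorem \ref{collapse} now gives a tree with the required edge groups, in which elliptic subgroups have fixed points. The action of $G$ on it is cocompact without a fixed point, so has a hyperbolic element.
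\end{proof}

\section{Crossing of cuts over groups of finite rank}\label{crossing}

We no longer assume that $H$ is elliptic.

\begin{definition}
The \emph{rank} of a subgroup $M$ is the least $r$ such that a subgroup of finite index in $M$ has a homomorphism to $\Z^r$ with elliptic kernel. It is infinite if there is no such $r$.
\end{definition}

\begin{lemma}\label{rank}
If $M$ has an elliptic normal subgroup $N$ such that $M/N$ is $VPC$, then $M$ has finite rank.
\end{lemma}

\begin{proof}
We use a result of Houghton, stated in Lemma 11.7 of \cite{SS}: if a $VPC$ group has a nontrivial almost invariant subset over a subgroup $P$, then $P$ is normal, with quotient $\Z$, in a subgroup of finite index.

Let $N$ fix $x$. The sets $x\triangle mx$, $m\in M$, are finite and $N$--invariant. They lie in finitely many $M$--orbits $M/M_j$ in $W$, and $N$ has finite orbits on each of these. Discard those on which $x$ is finite or cofinite. For each remaining $j$, the set $x$ gives a nontrivial almost invariant subset of $M/N$ over $M_jN/N$. So there is a normal subgroup $M_0\ge N$ of finite index in $M$ such that $N'=[M_0,M_0]N$ lies in every remaining $M_jN$. As $N'$ is normal in $M$, it has the same orbits as $N$ on each remaining $M/M_j$. So $N'$ preserves $x$ there, and is elliptic. Finally $M_0/N'$ is finitely generated abelian.
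\end{proof}

Assume now that $H$ has finite rank. Among all nontrivial cuts over subgroups of $H$, choose a $K$--cut $A$ for which the rank $r$ of $K$ is least. Passing to a subgroup of finite index, we arrange that $K$ maps onto $\Z^r$ with elliptic kernel. Let $c$ be a point fixed by this kernel. The kernel contains every elliptic element of $K$, since adjoining one would give an elliptic subgroup and lower the rank.

Call a subgroup \emph{good} if it has finite index in a conjugate of $K$. A \emph{character} of a good group is a nonzero homomorphism to $\Z$ which kills the elliptic elements. Its kernel has rank less than $r$, so our choice of $K$ gives:
\begin{equation}\label{triv}
\text{if $M\preceq\ker\chi$ for a character $\chi$, then every $M$--cut is trivial.}
\end{equation}

\begin{lemma}\label{char}
If a good group $K_1$ crosses an $M$--cut $B$, it has a character $\chi$ whose kernel contains $K_1\cap M$ with finite index. For each $x$, we have $kx\in B$ when $\chi(k)\gg0$, and $kx\notin B$ when $\chi(k)\ll0$.
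\end{lemma}

\begin{proof}
Let $N_1$ be the normal subgroup of elliptic elements of $K_1$, let it fix $y$, and put $L=K_1\cap M$. The set $Z=K_1\cap B(y)$ is a nontrivial $L$--almost invariant subset of $K_1$ and a union of cosets of $N_1$. Some $Z+Zk$ is nonempty, so $N_1\preceq L$. Hence $Z$ descends to a nontrivial almost invariant subset of the finitely generated abelian group $K_1/LN_1$. This group must have two ends, which gives $\chi$ and the result for $x=y$. For other $x$, note that $\chi$ is bounded on $K_1\cap\delta_{xy}B$.
\end{proof}

Let $B$ be a cut over a good group $K_1$ with a character $\chi$. Write $\delta_{xy}B=\bigcup K_1g_i$. We call the set of $kg_i$ with $\chi(k)\ge0$ the \emph{positive half} of $\delta_{xy}B$. It is well defined up to a $(\ker\chi)$--finite set. The next lemma plays the part of Lemma 2.11 of \cite{DS}.

\begin{lemma}\label{half}
Let $B$ be nontrivial and let $L=\ker\chi$. There is no subset $E$ of $Q$, invariant under a subgroup of finite index in $L$, such that every $\delta_{xy}E$ is $L$--almost equal to the positive half of $\delta_{xy}B$.
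\end{lemma}

\begin{proof}
Suppose $E$ exists, and take $h\in K_1$ with $\chi(h)>0$. As $h$ normalises $L$, the set $T=E+hE$ is a cut over a subgroup of finite index in $L$. By \eqref{triv}, $T(c)$ or its complement is an $L$--finite set $F$. Let $x=gc$ and $y=g'c$, where $g,g'\notin K_1F$. No $h^nT$ separates $x$ from $y$, so $h^{-n}$ lies in $\delta_{xy}E$ for all $n$ or for none. It does not for $n\gg0$. For $n\ll0$ it does exactly when $B$ separates $x$ from $y$. So $B$ does not separate them. Thus $B(c)$ is constant off the $K_1$--finite set $K_1F$, and $B$ is trivial, a contradiction.
\end{proof}

\begin{lemma}\label{symm}
Let $B$ be a nontrivial cut over a good group $K_1$. If $K_1$ crosses an $M$--cut $B'$, then $M$ crosses $B$.
\end{lemma}

\begin{proof}
If not, we may assume that every $M\cap B(x)$ is $K_1$--finite. Put $E=B\cap B'$, and take $\chi$ from Lemma \ref{char}. As in Lemma \ref{corner}, $\delta_{xy}E\cap\delta_{xy}B'$ is $(K_1\cap M)$--finite. An element $kg_i$ of $\delta_{xy}B$ lies in $\delta_{xy}E$ if $\chi(k)\gg0$, and does not if $\chi(k)\ll0$. This contradicts Lemma \ref{half}.
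\end{proof}

For the rest of this section and the next, we assume that $K$ crosses some translate $A'$ of $A$. Let $K'$ be the corresponding conjugate of $K$, and let $\Comm(K)$ be the commensuriser of $K$ in $G$.

\begin{lemma}\label{comm}
If $a\in\Comm(K)$, then $aA$ is equivalent to $A$ or to $A^*$. If $K$ has infinite index in $\Comm(K)$, then a subgroup of finite index in $G$ maps onto $\Z$ with kernel commensurable with $K$.
\end{lemma}

\begin{proof}
The group $K_1=K\cap aKa^{-1}$ crosses $A'$. Suppose the $K_1$--cut $A+aA$ is nontrivial. By Lemma \ref{symm}, $K'$ crosses each of $A$, $aA$ and $A+aA$. The three characters have commensurable kernels, so are proportional. For suitable $t\in K'$ and large $n$, all three cuts then separate $t^nc$ from $t^{-n}c$, which is impossible. This proves the first part.

Choose $t\in K'$ which skewers $A$. By the first part, each $aA$ with $a\in\Comm(K)$ separates some $t^jc$ from $t^{j+1}c$. So these cosets $aK$ lie in finitely many $\langle t\rangle$--orbits. If there are infinitely many cosets, a positive power of $t$ lies in $\Comm(K)$, and we replace $t$ by this power. Then $t$ lies in the group
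\[
G_0=\{a\in\Comm(K):aA\text{ is equivalent to }A\}.
\]
The set $F=(A+t^{-1}A)(c)$ is $K$--finite. As $t$ skewers $A$, we have $G=\langle t\rangle F$. So $G_0$ has finite index, and $G_0=\bigcup_{n,i}t^nKg_i$ for finitely many $g_i\in G_0$.

Define a homomorphism $\theta:G_0\to\Z$ by
\[
\theta(g)=\sum_{a\in G_0/K}\bigl(1_{aA}(gc)-1_{aA}(c)\bigr).
\]
It kills $K$, because $K$ has finite orbits on $G_0/K$. Since $t$ skewers every $aA$, each $\langle t\rangle$--orbit contributes $1$ to $\theta(t)$, so $\theta(t)>0$. Hence $\ker\theta$ lies in finitely many sets $t^nKg_i$, and is $K$--finite.
\end{proof}

From now on we also assume that $K$ has finite index in $\Comm(K)$. By a \emph{wall} we now mean an element $w=g\Comm(K)$ of $G/\Comm(K)$. We put $A_w=gA$ and $K_w=gKg^{-1}$. There are finitely many choices for these, and they agree up to equivalence, complementation and commensurability. Walls $w$ and $u$ \emph{cross} if $K_w$ crosses $A_u$. This relation is symmetric by Lemma \ref{symm}, and every wall crosses some other.

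\begin{lemma}\label{prop}
The characters of $K_w$ given by the walls which cross $w$ are all proportional. Let $\chi_w$ be one of them and $L_w$ its kernel. If $u$ crosses $w$, then $L_u\sim L_w$. For all $u\ne w$, we have $K_u\cap K_w\le L_w$.
\end{lemma}

\begin{proof}
Suppose that $u$ and $u'$ give characters $\chi$ and $\chi'$ of $K_w$ which are not proportional. Then some $l\in K_w\cap K_u$ has $\chi'(l)>0$, and so skewers $A_{u'}$. Thus $K_u$ crosses $A_{u'}$, with a character $\psi'$ such that $\psi'(l)\ne0$. It also crosses $A_w$, with a character $\psi$ such that $\psi(l)=0$. So some $t\in K_u\cap K_{u'}$ has $\psi(t)>0$, and skewers $A_w$.

The group $K_w\cap K_u$ has finite index in a normal subgroup of $K_u$, so $t$ commensurises it. Similarly $t$ commensurises $K_w\cap K_{u'}$. Hence $K_w\cap tK_wt^{-1}$ contains subgroups of finite index in both $\ker\chi$ and $\ker\chi'$, and so has finite index in $K_w$. The same holds for $t^{-1}$, so $t\in\Comm(K_w)$. But no positive power of $t$ lies in $K_w$, contrary to our assumption.

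If $u$ crosses $w$, then $L_u\sim K_u\cap K_w\sim L_w$. Finally suppose that $k\in K_u\cap K_w$ has $\chi_w(k)\ne0$, and let $v$ cross $w$. Then $k$ or $k^{-1}$ skewers $A_v$, so $u$ crosses $v$ and $\chi_u(k)\ne0$. As $L_u\sim L_v\sim L_w$, we get $K_u\sim K_w$, so $u=w$.
\end{proof}

The two directions $\chi_w\to\pm\infty$ in $K_w$ are the \emph{ends} $w^\pm$ of $w$. They are permuted by $G$. Let $u\ne w$. By Lemmas \ref{char} and \ref{prop}, the points $kx$ with $k\in K_w$ and $\chi_w(k)\gg0$ all lie in one side of $A_u$. This side does not depend on $x$, and is unaffected by replacing $A_u$ by an equivalent cut. We say that $w^+$ lies in this side, and similarly for $w^-$. The two ends lie in opposite sides exactly when $w$ crosses $u$. Choose $t_w\in K_w$ with $\chi_w(t_w)>0$.

\begin{lemma}\label{fin}
Given a wall $w$ and $x\in Q$, only finitely many translates of $A$ separate $x$ from both ends of $w$.
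\end{lemma}

\begin{proof}
Let $t=t_w$. Such a translate $B$ separates some $t^jx$ from $t^{j+1}x$, so lies in one of finitely many $\langle t\rangle$--orbits. It separates $t^jx$ from the ends of $w$ for only finitely many $j$. So only finitely many $t^{-j}B$ have the stated property.
\end{proof}

\section{The action on the circle}\label{circle}

Let $\Phi$ be a component of the graph in which crossing walls are joined, and let $J$ be its stabiliser. Let $\mathcal E$ be the set of ends of walls in $\Phi$. The groups $L_w$, $w\in\Phi$, are all commensurable, and we let $L$ be any group in their class.

\begin{lemma}\label{order}
The set $\mathcal E$ has a cyclic order, preserved or reversed by each element of $J$, in which the ends lying in the two sides of $A_w$ form the two arcs between $w^+$ and $w^-$.
\end{lemma}

\begin{proof}
Take a connected finite family $w_1,\dots,w_n$ in $\Phi$, with $n\ge2$, and write $A_i$ for $A_{w_i}$. We form a graph with one edge for each of the $2n$ ends. An end $p$ of $w_i$ joins the two sets obtained by intersecting a side of $A_i$ with the sides of all the other $A_j$ which contain $p$. The vertices are the sets which arise in this way. For each vertex $E$ and suitable $x$, the set $E(x)$ contains all $k$ far out in the direction of some end, and so is not $L$--finite.

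Let $E$ be the union of a set of vertices. It is invariant under a subgroup of finite index in $L$. The set $\delta_{xy}E$ is $L$--almost equal to the union of those halves of the $\delta_{xy}A_i$ whose edges leave the set of vertices. So the graph is connected by \eqref{triv}, and no edge separates it by Lemma \ref{half}. In particular it contains a circuit.

Let $w_i$ cross $w_j$, and choose an end of each. One of the four corners of the pair $(A_i,A_j)$ is left by exactly these two edges. So a circuit contains both edges or neither. As our family is connected, a circuit contains all the edges. The graph is therefore a circle, and the two edges of $w_i$ cut it into the two sides of $A_i$.

If we enlarge the family, the old graph is obtained from the new one by contracting the new edges. So these cyclic orders agree up to reversal, and they define the required order on $\mathcal E$.
\end{proof}

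\begin{lemma}\label{dyn}
Let $w\in\Phi$ and $h=t_w$.
\begin{enumerate}
\item An order preserving element of $J$ which fixes ends of two distinct walls fixes $\mathcal E$ pointwise. The kernel of the action on $\mathcal E$ is commensurable with $L$.
\item If $v\in\Phi$ and $v\ne w$, only finitely many walls cross both $w$ and $v$.
\item If $h$ skewers $A_u$, each end $p\ne w^+$ in $\mathcal E$ lies outside $h^nA_u$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) By Lemma \ref{prop}, the common stabiliser of two distinct walls in $\Phi$ is commensurable with $L$. So it has finite orbits on $\mathcal E$. An order preserving map with a fixed point fixes all its periodic points. Both assertions follow.

2) The element $h$ fixes $w^\pm$ and preserves the order, and no nonzero power of $h$ fixes another wall. So the $\langle h\rangle$--orbit of any other end is strictly monotone in one of the arcs of $w$. The walls crossing $w$ form finitely many $\langle h\rangle$--orbits, since each separates some $h^jc$ from $h^{j+1}c$.

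Let $P$ be the set of ends of walls crossing both $w$ and $v$. By monotonicity, $P$ differs finitely from a finite union of half-orbits of $h$. The same holds for $t=t_v$. Suppose that $P$ is infinite. Then a half-orbit of $h$ and a half-orbit of $t$ in $P$ share infinitely many points. They converge from the same side to a point $q$ of the Dedekind completion, which is fixed by $h$ and $t$. The points of $P$ near $q$ on that side form a monotone sequence $p_1,p_2,\dots$.

Both $h$ and $t$ preserve the order, and preserve $P$ up to a finite set. So $hp_i=p_{i+a}$ and $tp_i=p_{i+b}$ for large $i$, where $a,b\ne0$. By part 1), $h^bt^{-a}$ acts trivially on $\mathcal E$. Then $h^b$ fixes $v$, a contradiction.

3) This is clear for $p=w^-$. Let $p$ be an end of $v\ne w$. For large $n$, we have $c\notin h^nA_u$, and by part 2) both ends of $v$ lie in one side of $h^nA_u$. Now apply Lemma \ref{fin}.
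\end{proof}

From now on $L$ denotes the kernel of the action on $\mathcal E$. Part 3), and the same statement for $h^{-1}$, show that the order on $\mathcal E$ is dense. As $\mathcal E$ is countable, its completion is a circle $S^1$, on which $J/L$ acts faithfully. They also show that $t_w^n$ converges to $w^+$ uniformly on compact subsets of $S^1-\{w^-\}$, and similarly for $t_w^{-n}$. The stabiliser of $w$ in $J/L$ contains $\langle t_w\rangle$ with finite index.

By a Fuchsian group we mean a discrete group of isometries of the hyperbolic plane, which may reverse orientation. The convergence group theorem \cite{Tuk,Gab,CJ} states that a group of homeomorphisms of $S^1$ which acts properly discontinuously on distinct triples is conjugate to a Fuchsian group.

\begin{proposition}\label{fuchs}
The action of $J/L$ on $S^1$ is conjugate to that of a Fuchsian group of finite covolume.
\end{proposition}

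\begin{proof}
Suppose there are distinct $g_n\in J/L$ and triples $\tau_n$ such that $\tau_n\to\tau$ and $g_n\tau_n\to\tau'$, where $\tau$ and $\tau'$ are triples of distinct points. Choose a connected finite family $\Theta\subset\Phi$ with an end in each of the three open arcs of $\tau$, and similarly $\Theta'$ for $\tau'$. For large $n$, both $g_n\Theta$ and $\Theta'$ have an end in each arc of $g_n\tau_n$. Draw walls as chords of the disc. Two connected unions of chords which each meet all three arcs must intersect. So after passing to a subsequence, there are $u\in\Theta$ and $v\in\Theta'$ such that either every $g_nu$ equals $v$, or every $g_nu$ crosses $v$.

After passing to a further subsequence, we can write $g_n=h'_ngh_n$, with $g$ fixed, $h_n\in\langle t_u\rangle$ and $h'_n\in\langle t_v\rangle$. Moreover either $gu$ crosses $v$ or every $h'_n$ is trivial. We may assume that each of the two sequences of exponents is constant or tends to $\pm\infty$. Consider the equation
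\[
gh_n\tau_n=(h'_n)^{-1}g_n\tau_n .
\]
If $h_n$ is constant, the left side tends to a triple of distinct points. Otherwise at least two of its three points tend to the same end of $gu$. The same holds for the right side, with $h'_n$ and $v$. As the $g_n$ are distinct, it follows that neither sequence is constant. So $gu$ crosses $v$ and shares an end with it, which is impossible.

Thus $J/L$ is Fuchsian. It acts on the connected crossing graph of $\Phi$ with finite quotient and finitely generated vertex stabilisers, so is finitely generated. Its limit set contains $\mathcal E$, so is all of $S^1$. Hence it has finite covolume.
\end{proof}

\begin{lemma}\label{nohyp}
Let $s\in J$ have orientation preserving hyperbolic image in $J/L$. There is a side $D$ of a wall in $\Phi$ such that each point of $Q$, and each end of a wall not in $\Phi$, lies in $s^nD$ for $n\ll0$ and outside $s^nD$ for $n\gg0$.
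\end{lemma}

\begin{proof}
Some $u\in\Phi$ has ends which separate the fixed points of $s$. This is clear if those fixed points are the ends of a wall. Otherwise discreteness shows that neither lies in $\mathcal E$. Each arc between them contains both ends of some wall, and $u$ exists because $\Phi$ is connected.

Let $D$ be the side of $A_u$ towards the attracting point. Both ends of $u$ lie in $s^nD$ for $n<0$, and outside it for $n>0$. Lemma \ref{fin}, applied to $u$, gives the result for points of $Q$. A wall $v\notin\Phi$ crosses no $s^nu$, so Lemma \ref{fin}, applied to $v$, gives the rest.
\end{proof}

A subgroup of $J/L$ with no hyperbolic element is finite or parabolic, where parabolic means that it fixes a cusp. In particular this applies to the image of any elliptic subgroup of $J$.

\begin{proposition}\label{edge}
If $J\ne G$, there is $P\le J$, containing $L$ and with finite or parabolic image, such that $G$ has an $\cS$--adapted splitting over a subgroup commensurable with a subgroup of $P$.
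\end{proposition}

\begin{proof}
We first show that if a wall $u$ is not in a component $\Phi'$, then all ends of walls in $\Phi'$ lie in one side of $A_u$. Let $v$ and $v'$ be crossing walls in $\Phi'$. Let $D_u$ be the side of $A_u$ not containing the ends of $v$, and $D_v$ the side of $A_v$ not containing the ends of $u$. By Lemma \ref{corner}, $D_u\cap D_v$ is a cut over $K_u\cap K_v\le L_v$, so is trivial by \eqref{triv}. If the ends of $v'$ lay in $D_u$, then $t_{v'}$ or its inverse would skewer this cut. So they do not, and the assertion follows by connectedness.

Now divide the components other than $\Phi$ into classes, placing two in the same class if no wall of $\Phi$ separates them. There are such components, as $G$ is transitive on walls and $J\ne G$. Let $C$ be a class and $P$ its stabiliser in $J$. Then $P\ge L$, and by Lemma \ref{nohyp} the image of $P$ has no hyperbolic element. Put
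\[
Y=\{g\in G:g\Phi\in C\}.
\]
Then $PY=Y$ and $YJ=Y$.

For $a\in G$, the cosets of $P$ in $Y+Ya^{-1}$ correspond to the translates $(\Phi',C')$ of $(\Phi,C)$ such that $C'$ contains just one of $\Phi$ and $a\Phi$. Each $\Phi'$ occurs at most twice. It must be $\Phi$, or $a\Phi$, or contain a wall separating these two. Fix $w\in\Phi$ and $x\in Q$. A wall separating $\Phi$ from $a\Phi$ separates $x$ from both ends of $w$ or from both ends of $aw$. By Lemma \ref{fin} there are finitely many such walls, and their number is bounded as $a$ varies over the stabiliser of $x$. So $Y$ is $P$--almost invariant, and Lemma \ref{ell}, applied to $Y$, shows that it is adapted to $\cS$.

The set $Y^*$ contains $J$, which is not $P$--finite. The set $Y$ contains a coset $gJ$ with $g\Phi\ne\Phi$. If this were $P$--finite, then a subgroup of finite index in $gJg^{-1}$ would preserve $\Phi$, contrary to Lemma \ref{nohyp} for $g\Phi$. So $Y$ is nontrivial. It is adapted to $P$, and Theorem \ref{krop} applies.
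\end{proof}

\section{The Relative Torus Theorem}\label{torussec}

We first state a special case. A group is \emph{slender} if all its subgroups are finitely generated. It satisfies the \emph{weak minimal condition} if it has no infinite descending chain of subgroups, each of infinite index in its predecessor. The $VPC$ groups and the Tarski monsters have both properties.

\begin{theorem}\label{slender}
Let $(G,\cS)$ be relatively finitely generated. Suppose that $G$ has a nontrivial $\cS$--adapted almost invariant subset over a slender subgroup $H$ satisfying the weak minimal condition. Then $G$ has an $\cS$--adapted splitting over a slender subgroup, or $G$ is slender, or $G$ is slender--by--Fuchsian with each member of $\cS$ having finite or parabolic image.
\end{theorem}

Here is the general result.

\begin{theorem}[The Relative Torus Theorem]\label{torus}
Let $(G,\cS)$ be relatively finitely generated, and let $X$ be a nontrivial $\cS$--adapted $H$--almost invariant subset of $G$. Suppose that $X$ is adapted to a normal subgroup $N$ of $H$ such that $H/N$ is $VPC$. Then one of the following holds.
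\begin{enumerate}
\item $G$ has an $\cS$--adapted splitting over a subgroup commensurable with a subgroup of $H$.
\item A subgroup of finite index in $G$ maps onto $\Z$, with kernel commensurable with a subgroup of $H$.
\item There are subgroups $L\lhd J\le G$ such that $L$ is commensurable with a subgroup of infinite index in $H$, and $J/L$ is Fuchsian of finite covolume. Moreover, either
\begin{enumerate}
\item $J=G$, and each member of $\cS$ has finite or parabolic image; or
\item $G$ has an $\cS$--adapted splitting over a subgroup commensurable with a subgroup of $J$ whose image is finite or parabolic.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark}
If $N$ has property FW, then every almost invariant set is adapted to $N$. So the theorem applies unconditionally when $H$ is an extension of such a group by a $VPC$ group.

To recover Theorem 15.2 of \cite{SS}, take $N=1$ and $H$ of length $n+1$. The minimality hypothesis there forces the group $K$ of section \ref{crossing} to have finite index in $H$. So cases 1) and 3b) give splittings over $VPC$ groups of length at most, and hence exactly, $n+1$. In case 2), $G$ is $VPC$ of length $n+2$, and in case 3a), $L$ has length $n$. In this last case each cusp must contain the infinite image of a conjugate of a member of $\cS$. For otherwise, as in \cite{SS}, an arc with both ends in that cusp would give an adapted splitting over a group of length $n$.
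\end{remark}

\begin{proof}[Proof of Theorem \ref{torus}]
By Lemma \ref{rank}, $H$ has finite rank. Choose $A$, $K$ and $c$ as in section \ref{crossing}.

Suppose that $K$ crosses no translate of $A$. The group $K$ is generated by a finite set and a subgroup fixing $c$. So the translates which separate points of $Kc$ form finitely many $K$--orbits. In each orbit, $c$ lies in finitely many members or in all but finitely many, because $K$ crosses none of them. Hence the number of translates separating $c$ from $kc$ is bounded for $k\in K$. By Lemma \ref{ell}, the nontrivial $\cS$--adapted set $A(c)$ is adapted to $K$, and Theorem \ref{krop} gives case 1).

Now suppose that $K$ crosses some translate of $A$. If $K$ has infinite index in $\Comm(K)$, then Lemma \ref{comm} gives case 2). Otherwise Proposition \ref{fuchs} provides $J$ and $L$, where we take $\Phi$ to contain the wall of $A$. If $J=G$, Lemma \ref{nohyp} gives case 3a). If not, Proposition \ref{edge} gives case 3b).
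\end{proof}

\begin{proof}[Proof of Theorem \ref{slender}]
It suffices to show that $H$ has finite rank, since Theorem \ref{torus} then applies to a subgroup of finite index, and slenderness passes to extensions. Suppose not. By the weak minimal condition, some $M\le H$ has infinite rank while all its subgroups of infinite index have finite rank.

Let $x\in Q$. As $M$ is finitely generated and not elliptic, $x$ is infinite with infinite complement in some orbit $Mw\subset W$. Then $\{m\in M:w\in mx\}$ is a nontrivial $M_w$--almost invariant subset of $M$, adapted to all elliptic subgroups of $M$. The group $M_w$ has finite rank, so we can apply Theorem \ref{torus} to $M$ and a subgroup of finite index in $M_w$. Case 3) cannot occur in a slender group. In case 1) the tree is a line, by \cite{DSa}. So in either remaining case, a subgroup $M_0$ of finite index in $M$ maps onto $\Z$ with kernel $M'$ of finite rank.

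As $M'$ is finitely generated, it has a characteristic subgroup $M''$ of finite index which maps to some $\Z^r$ with elliptic kernel. Then $[M'',M'']$ is elliptic and normal in $M_0$, with $VPC$ quotient. Lemma \ref{rank} shows that $M$ has finite rank, a contradiction.
\end{proof}

We end by showing that $H/N$ cannot be allowed to be an arbitrary abelian group in Theorem \ref{torus}.

\begin{example}
Let $G=\Z_2\wr SL_3(\Z)$, with elements $(f,\gamma)$, and let $\cS$ be empty. Let $X$ consist of the elements with $f(1)\ne0$, and let $H$ be the abelian group of elements with $f(1)=0$ and $\gamma=1$. Right multiplication by $SL_3(\Z)$ preserves $X$, and right multiplication by the generator of $\Z_2$ alters it in just two cosets of $H$. So $X$ is a nontrivial $H$--almost invariant set. But $G$ has no splitting at all, by Cornulier and Kar \cite{CK}. Cases 2) and 3a) also fail, because the base group is torsion and $SL_3(\Z)$ has property (T).
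\end{example}

\end{document}
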